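\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{Rem}[thm]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\pa}{\partial}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fe}{\mathfrak e}
\newcommand{\dd}{\mathrm d_\eta}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}

\title[From many-body quantum dynamics to Vlasov--Benney]{From many-body quantum dynamics to the Vlasov--Benney equation and its Lenard--Balescu correction}
\author{Claude}
\date{Autonomous unpublished manuscript}

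\begin{document}

\begin{abstract}
We derive the Vlasov--Benney equation from the Schr\"odinger equation for $N$ particles whose interaction range $\ell$ shrinks like a power of $N$. The limit holds when $N\ell^{3d+3}\to\infty$, for as long as the Vlasov solution keeps enough Sobolev regularity and remains Penrose stable. It is uniform in the Planck constant $\eps\le\ell$, requires no sign of the potential, and covers fermions with $\eps=N^{-1/d}$. For quasi-free fermionic data, in a smaller polynomial range and on a time interval of order one, we also identify the first correction. It is the spatially inhomogeneous quantum Lenard--Balescu operator, with coefficient $(N\ell^{d+1})^{-1}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The many-body Schr\"odinger equation with a short-range potential}

This paper concerns the large scale dynamics of $N$ quantum particles in $\R^d$, $d\geq1$:
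\begin{equation}\label{schr}
i\eps\pa_t\Psi=H\Psi,\qquad H=\sum_{j}\frac{|P_j|^2}2+\frac1N\sum_{i<j}V_\ell(x_i-x_j),\qquad \Psi|_{t=0}=\Psi^0 .
\end{equation}
Here $P_j=-i\eps\nabla_{x_j}$ and $V_\ell=\ell^{-d}V(\cdot/\ell)$, with $V\in\mathscr S(\R^d)$ real and even. We always assume $0<\eps\le\ell\le1$. The wave function belongs to $\mathfrak H=L^2(\R^{dN};\mathfrak K)$, where $\mathfrak K$ is a separable Hilbert space on which $H$ does not act. This allows for spin, and for mixed states $\sum\lambda_i|\Psi_i\rangle\langle\Psi_i|$, represented by $(\sqrt{\lambda_i}\Psi_i)_i$.

When $N\to\infty$ and $\ell\to0$, the formal limit is the Vlasov--Benney equation
\begin{equation}\label{VB}
\pa_tf+v\cdot\nabla_xf-c_V\nabla_x\rho_f\cdot\nabla_vf=0,\qquad \rho_f=\int f\,dv,\quad c_V=\int V .
\end{equation}
Han-Kwan and Rousset \cite{HKR25} obtained \eqref{VB} as the semiclassical limit of the Hartree equation with $\ell=\eps$, under a Penrose condition. They motivate that Hartree equation by a formal derivation from \eqref{schr} for fermions. Our purpose is to prove that \eqref{VB} does describe the particles, and to compute the first term that it omits.

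\subsection{The Wigner equation and the quantum empirical measure}

Let $\zeta=(k,\xi)$ be dual to $(x,v)$, with $\wh g(\zeta)=\int e^{-i(k\cdot x+\xi\cdot v)}g\,dxdv$. The Weyl operators $W(\zeta)=e^{-i(k\cdot x+\xi\cdot P)}$ satisfy
\begin{equation}\label{weyl}
W(\zeta)\varphi(x)=e^{-ik\cdot(x-\eps\xi/2)}\varphi(x-\eps\xi),\qquad
\pa_\xi^\alpha W(\zeta)=W(\zeta)\big(-i(P-\eps k/2)\big)^\alpha .
\end{equation}
As in \cite{GP}, the quantum empirical measure is the operator-valued distribution $\mu_N$ defined by $\wh\mu_N(\zeta)=\frac1N\sum_jW_j(\zeta)$. Thus $\mu_N(a)$ is the average over the particles of the Weyl quantization of $a(x,v)$. The one-particle Wigner function is $f_N(t)=\langle\Psi(t),\mu_N\Psi(t)\rangle$.

Set $\sigma_\eps(y)=\frac2\eps\sin\frac{\eps y}2$ and $\sigma_0(y)=y$. The quantum version of $\nabla_x\phi\cdot\nabla_vg$ is
\begin{equation}\label{Theta}
\wh{\Theta[\phi]g}(k,\xi)=-(2\pi)^{-d}\int\wh\phi(p)\,\sigma_\eps(p\cdot\xi)\,\wh g(k-p,\xi)\,dp .
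\end{equation}
The Hartree equation is equivalent to the Wigner equation $\mathcal W(g)=0$, where
\[
\mathcal W(g)=\pa_tg+v\cdot\nabla_xg-\mathcal B(g,g),\qquad \mathcal B(g,h)=\Theta[V_\ell*\rho_g]h .
\]
The defect $\mathcal W(f_N)$ is the exact collision term of the many-body system.

\subsection{Previous derivations from particle systems}\mbox{}

\medskip\noindent{\bf Fixed potentials.} For $\ell=1$, the Vlasov equation was derived from \eqref{schr} in \cite{NS,Spohn}. See \cite{BPS,GMP,CLS} for quantitative results and \cite{FPS} for extended Fermi gases. Applied to $V_\ell$, these methods give constants that grow at least exponentially in a power of $1/\ell$, so that $\ell$ can only decay logarithmically in $N$. Near unstable states this restriction is real \cite{HKN}.

\medskip\noindent{\bf Shrinking potentials.} For fermions with $\ell=N^{-\beta}$, the equilibrium problem is treated in \cite{LMT}. The quantum dynamical results that we know of concern monokinetic states and lead to fluid equations, as in \cite{CSWZ}. For Newtonian particles with independent data in dimension three, Feistl and Pickl \cite{FP} state the limit to \eqref{VB} for $\beta<1/7$. Their approach compares individual trajectories and does not apply to \eqref{schr}. See also \cite{CCN} for a related classical limit, and \cite{CR} for polynomially long times near stable stationary states of classical systems.

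\medskip\noindent{\bf Collisional corrections.} The Lenard--Balescu correction was obtained for classical, spatially homogeneous systems in \cite{Due} on logarithmic times, and in \cite{DSR} on polynomial times in a linearized regime. For \eqref{schr} in the weak coupling limit, where there is no screening, see \cite{BCEP}.

\subsection{The Penrose stability condition}

\begin{definition}
For $\kappa\in[0,1]$, $\re z\geq0$, $\eta\in\R^d$ and a profile $\mathbf f(v)$, set
\[
\mathcal P_\kappa(z,\eta,\mathbf f)=-\wh V(\eta)\int_0^\infty e^{-zu}\,\sigma_\kappa(u|\eta|^2)\,\mathcal F_v\mathbf f(u\eta)\,du .
\]
We say that $f(t,x,v)$ is $(\kappa,c_0)$-stable if $|1-\mathcal P_\kappa(z,\eta,f(t,x,\cdot))|\ge c_0>0$ for all $t,x,z,\eta$.
\end{definition}

For $\kappa=1$ this is the condition of \cite{HKR25}, and for $\kappa=0$ it is the classical one. It is open with respect to $f$. It is also open with respect to $\kappa$, because $|\pa_\kappa\sigma_\kappa(y)|\le y^2$. It holds for small data, and for local Maxwellians or Fermi--Dirac profiles of any size if $\wh V\ge0$, see \cite{HKR25}.

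Let $\mathrm H^m_r$ have the norm $\|\jb v^r(1-\Delta_{x,v})^{m/2}f\|_{L^2}$, and let $E^m=\mathrm H^m_m$. By the main theorem of \cite{HKR25}, applied with a dilated potential, any stable Schwartz datum gives for each $m$ a stable solution of \eqref{VB} in $C([0,T];E^m)$, for some $T>0$.

\subsection{Main results}

Fix $r=d+1$ and $s=3d+4$. We measure the velocity moments of a state, and its mean square distance to a function $F$ at resolution $\ell$, by
\begin{align*}
\mathcal M(\Psi)^2&=\|\Psi\|^2+\frac1N\sum_j\sum_{|\alpha|\le r}\|P_j^\alpha\Psi\|^2,\\
\mathcal D(\Psi,F)^2&=\sum_{|\alpha|\le r}\int\jb{\ell\zeta}^{-2s}\big\|\pa_\xi^\alpha\big(\wh\mu_N(\zeta)-\wh F(\zeta)\big)\Psi\big\|^2d\zeta .
\end{align*}
Our main result is a weak-strong stability estimate between \eqref{schr} and \eqref{VB}.

\begin{thm}\label{thm1}
There is an integer $m=m(d)$ with the following property. Let $f\in C([0,T];E^m)$ be a real solution of \eqref{VB}, let $\|\Psi^0\|=1$, and assume:

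\smallskip\noindent{\bf A1. Penrose stability.} $f$ is $(\eps/\ell,c_0)$-stable on $[0,T]$.

\smallskip\noindent{\bf A2. Initial bounds.} $\mathcal M(\Psi^0)\le M_0$, and $F^0$ is a real function with $\|F^0-f(0)\|_{E^m}\le M_0\ell$.

\smallskip\noindent Then, for every $a\in H^s(\R^{2d})$,
\begin{equation}\label{main}
\sup_{[0,T]}\Big\|\Big(\mu_N(a)-\int af(t)\Big)\Psi(t)\Big\|\le C\|a\|_{H^s}\Big(\ell+\frac{\mathcal D(\Psi^0,F^0)}{\ell^{(d+3)/2}}+\frac1{N\ell^{(5d+7)/2}}\Big).
\end{equation}
The constant $C$ depends only on $d,V,T,c_0,M_0$ and $\sup_t\|f(t)\|_{E^m}$.
\end{thm}

Here are natural data. Assume that $f^0=f(0)$ is a probability density with $\jb v^mf^0\in L^1$. Set $\gamma^0=\int f^0(y)|y\rangle\langle y|\,dy$, where $|y\rangle$ is the normalized Gaussian coherent state at $y\in\R^{2d}$. For fermions with $q$ spin states, assume the Pauli bound
\begin{equation}\label{pauli}
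\mathfrak p_N\|f^0\|_\infty\le1,\qquad\mathfrak p_N=(2\pi\eps)^dN/q .
\end{equation}
Then $\omega=\frac Nq\gamma^0\otimes1_{\mathbb C^q}$ satisfies $0\le\omega\le1$ and $\Tr\omega=N$. By \emph{the quasi-free state} we mean the gauge invariant quasi-free state on Fock space with one-particle density matrix $\omega$. On Fock space, the factor $1/N$ in $H$ and $\mu_N$ is the same in every sector.

\begin{cor}\label{cor}
Assume {\bf A1}, with $m$ increased by $2$. The left-hand side of \eqref{main} is at most
\[
C\|a\|_{H^s}\big(\ell+(N\ell^{3d+3})^{-1/2}\big)
\]
for the product state $(\gamma^0)^{\otimes N}$. Under \eqref{pauli}, the same bound holds for the quasi-free state, for a suitable state of exactly $N$ fermions with one-particle density matrix $\omega$, and for suitable Slater determinants.
\end{cor}

We turn to the collision term. Given $\kappa$ and $\mathfrak p$, set
\[
\dd h(v)=\frac{h(v+\frac{\kappa\eta}2)-h(v-\frac{\kappa\eta}2)}\kappa,\qquad
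f_\eta(v)=f(v+\tfrac{\kappa\eta}2)\big(1-\mathfrak pf(v-\tfrac{\kappa\eta}2)\big),
\]
with $\dd=\eta\cdot\nabla_v$ if $\kappa=0$. The dielectric function is $\fe(\eta,v)=1-\mathcal P_\kappa(-i\eta\cdot v,\eta,f)$. The quantum Lenard--Balescu operator acts at fixed $(t,x)$ by
\begin{equation}\label{Q}
Q(f)(v)=\frac\pi{(2\pi)^d}\int\wh V(\eta)^2\,\dd\Big[\int\frac{\delta(\eta\cdot(v-v_*))}{|\fe(\eta,v)|^2}\Big(f_\eta(v_*)\dd f(v)-f_\eta(v)\dd f(v_*)\Big)dv_*\Big]d\eta .
\end{equation}

\begin{thm}\label{thm2}
There is $\beta_1=\beta_1(d)>0$ with the following property. Let $\ell=N^{-\beta}$ with $0<\beta<\beta_1$, and assume $\eps/\ell\to\kappa$, $\mathfrak p_N\to\mathfrak p$ and \eqref{pauli}. Let $f$ be a $(\kappa,c_0)$-stable solution as above, with $m=m(d,\beta)$ large enough, and let $\Psi^0$ be the quasi-free state. Then there is $T_0>0$, independent of $N$, such that
\[
\pa_tf_N+v\cdot\nabla_xf_N-\mathcal B(f_N,f_N)=\frac1{N\ell^{d+1}}\big(Q(f)+R_N\big),
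\]
where $\wh R_N(\cdot,\zeta)\to0$ in $L^1(0,T_0)$ for every $\zeta\in\R^{2d}$.
\end{thm}

A restriction on $\ell$ is necessary. The limit is false in the literal scaling of the formal argument in \cite{HKR25}, where the exchange term is neglected.

\begin{prop}\label{neg}
There are a Gaussian $V$ and a $(1,1/2)$-stable solution $f$ on some $[0,T]$ such that, for $q=1$, $\ell=\eps=N^{-1/d}$ and the quasi-free state, $f_N(T)$ does not converge to $f(T)$ in the sense of distributions.
\end{prop}

Some comments are in order.
\begin{itemize}
\item Corollary \ref{cor} gives \eqref{VB} for fermions with a fixed number of spin states, $\eps=N^{-1/d}$ and $\ell=N^{-\beta}$, for all $0<\beta<1/(3d+3)$. It also covers $\ell=\eps$ when $N\eps^{3d+3}\to\infty$, which for fermions requires $q$ large. To our knowledge, this is the first derivation of \eqref{VB} from quantum particles with a polynomially small range, outside the monokinetic case.
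\item Theorem \ref{thm1} needs no smallness of $T$ or $f$, and no symmetry or factorization of $\Psi^0$. The Wigner function $f_N(0)$ need not be smooth. Since \eqref{main} is a bound in norm, it can be applied to products $\mu_N(a_1)\cdots\mu_N(a_j)$, and this gives propagation of chaos.
\item In units of the range, there are $N\ell^d$ particles per interaction volume. The mean-field description is thus justified for times $o((N\ell^d)^{1/(2d+3)})$, far from equilibrium.
\item For $\kappa>0$, $Q$ is the Uehling--Uhlenbeck operator with screened cross section $|\wh V/\fe|^2$. For $\kappa=\mathfrak p=0$ it is the classical Lenard--Balescu operator. It vanishes if $d=1$.
\item For $d\ge2$, Theorem \ref{thm2} suggests that the sharp condition for \eqref{VB} is $N\ell^{d+1}\to\infty$. We do not reach this threshold, and we do not derive the collisional equation that is expected there.
\end{itemize}

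\subsection{Notations}
The symbol $\lesssim$ hides constants independent of $N,\ell,\eps$. The letter $M$ denotes a large integer depending only on $d$, $r$ and the weights in use. Scalar products are antilinear in the first argument. Linear estimates in Hilbert norms extend to Hilbert-valued functions by expansion in an orthonormal basis, and we use this freely.

\section{Strategy and organization of the paper}

\noindent$\bullet$ {\bf Linear theory.} In Sections \ref{sec3} and \ref{sec4} we bound the linearized Wigner flow in norms weak enough to contain $\mu_N$. The averaging effect comes from a Morawetz type multiplier, in the spirit of \cite{JLT,AL}. The Penrose condition is used through a calculus with large parameter, as in \cite{HKR16,HKR25}. We then build an energy whose dissipation controls the density fluctuation.

\medskip\noindent$\bullet$ {\bf Damping.} The nonlinear term makes this energy grow at a rate proportional to the fluctuation of the potential, which is large on unlikely configurations. For classical particles one would use a stopping argument, as in \cite{BP}. The key idea here is that this rate is a function $n(t,X)$ of the positions alone. We add the absorbing potential $-i\eps n$ to $H$. For the damped dynamics the nonlinear term is absorbed, and the estimate becomes linear. Its dissipation in turn bounds $n\Phi$, where $\Phi$ is the damped state, and so shows that the damping hardly changes the state. This is done in Sections \ref{sec5} and \ref{sec6}.

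\medskip\noindent$\bullet$ {\bf Collisions.} In Section \ref{sec7}, applying the same estimate twice shows that the fluctuations follow the linearized flow. We solve that flow at scale $\ell$, and recover the dressed test particles of Rostoker \cite{Ros}.

\section{Preliminaries for the Wigner equation}\label{sec3}

\subsection{Weighted norms and bilinear estimates}

In this section and in Proposition \ref{lin}, $r\ge d+1$ is arbitrary. For a weight $w(\zeta)$, set
\[
(g,h)_w=\sum_{|\alpha|\le r}\int w\,\overline{\pa^\alpha_\xi\wh g}\,\pa_\xi^\alpha\wh h\,d\zeta,\qquad\|g\|_w^2=(g,g)_w,\qquad|\varrho|_w^2=\int w(k,0)\jb k|\wh\varrho(k)|^2dk .
\]
Write $\mathbf g=(\sum_{|\alpha|\le r}|\pa_\xi^\alpha\wh g|^2)^{1/2}$. By Sobolev embedding,
\begin{equation}\label{trace}
|\wh g(k,\xi)|^2\lesssim\int_{|\xi'-\xi|\le1}\mathbf g(k,\xi')^2d\xi' .
\end{equation}
Let $w_j=\jb{\ell\zeta}^{-2j}$. A \emph{standard weight} is a function $w=\jb\zeta^\lambda w_j$, with $\lambda\in\R$ and $j\ge0$. Uniformly in $\ell$, it satisfies
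\[
|\nabla^iw|\lesssim\jb\zeta^{-i}w,\qquad w(\zeta+\zeta')\lesssim\jb{\zeta'}^Mw(\zeta),\qquad w(k,\xi+uk)\simeq w(k,\xi)\quad(|u|\le1).
\]
We also use
\[
[\phi]=\int\jb p^M|\wh\phi|\,dp,\qquad\{\phi\}=\frac1\ell\int|p|\jb{\ell p}^M|\wh\phi|\,dp,\qquad\Lambda=\frac{\jb\xi^6}{\jb k}.
\]

\begin{lem}\label{bil}
Let $\phi$ be real and let $w$ be a standard weight.
\begin{itemize}
\item[i)] If $a$ is real and $|a|+|\xi||\nabla_ka|\lesssim1$, then $|\re(g,\Theta[\phi]g)_{wa}|\lesssim[\phi]\|g\|_w^2$.
\item[ii)] If $a\ge0$ and $|\nabla_k^ia|\le C_a\jb\zeta^{-i}$ for $i\le2$, then
\[|\re(g,\Theta[\phi]g)_{wa}|\lesssim[\phi]\big(\|g\|^2_{w(a+|\xi||\nabla_ka|)}+C_a\|g\|^2_{w/\jb\zeta}\big).\]
\item[iii)] $|\re(g,\Theta[\phi]g)_{w_j}|\lesssim\{\phi\}\|g\|_{w_j}^2$ and $\|\Theta[\phi]g\|_{w_{j+1}}\lesssim\{\phi\}\|g\|_{w_j}$.
\item[iv)] $\|\Theta[V_\ell*\varrho]F\|_{w\Lambda}\lesssim|\varrho|_{ww_2}\|F\|_{\mathrm H^M_r}$.
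\end{itemize}
\end{lem}

\begin{proof}
Since $\eps\le\ell$,
\begin{equation}\label{sig}
|\sigma_\eps(p\cdot\xi)|\le|p||\xi|,\qquad|\pa_\xi^\alpha\sigma_\eps(p\cdot\xi)|\le|p|\jb{\ell p}^r\quad(1\le|\alpha|\le r).
\end{equation}
At fixed $\xi$, the operator \eqref{Theta} is skew-adjoint on $L^2_k$. When no derivative falls on $\sigma_\eps$, only its commutator with the weight contributes to the real part. Hence, for any real weight $\varpi$, the quantity $|\re(g,\Theta[\phi]g)_\varpi|$ is bounded by a constant times
\[
\iint|p||\wh\phi(p)|\Big(|\xi||\varpi(k,\xi)-\varpi(k-p,\xi)|+\jb{\ell p}^r|\varpi(k,\xi)|\Big)\mathbf g(k,\xi)\mathbf g(k-p,\xi)\,dp\,d\zeta .
\]
Suppose that the bracket is bounded both by $K(p)\varpi'(k,\xi)$ and by $K(p)\varpi'(k-p,\xi)$. By Cauchy--Schwarz, the integral is then at most $\|g\|^2_{\varpi'}\int|p|K|\wh\phi|$. Taylor's formula allows the following choices:
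\begin{itemize}
\item[] in i), $K=C\jb p^{M-1}$ and $\varpi'=w$;
\item[] in ii), the same $K$ and $\varpi'=w(a+|\xi||\nabla_ka|+C_a/\jb\zeta)$;
\item[] in iii), $K=C\jb p\jb{\ell p}^{M-1}$ and $\varpi'=w_j$.
\end{itemize}
The second bound in iii) follows from \eqref{sig}, $\jb\xi\le\ell^{-1}\jb{\ell\zeta}$ and Young's inequality. For iv), use \eqref{sig}, the bound $(w\Lambda)(k,\xi)\lesssim w(p,0)\jb p^{-1}\jb{(k-p,\xi)}^M$, the rapid decay of $\wh V(\ell p)$, and Young's inequality in $k$.
\end{proof}

\subsection{A quantum averaging lemma}

Define
\[
c=\frac{k\cdot\xi}{\jb k\jb\xi},\qquad b=\frac{\jb k}{\jb\zeta}(1+c),\qquad D=\frac{\jb k^2(1-c^2)}{\jb\zeta\jb\xi},\qquad Y=\frac{1+c}{1-c}.
\]
We have $0\le b\le2$, $|\nabla_kb|\lesssim\jb\zeta^{-1}$ and $1-c^2\ge\jb\xi^{-2}$. A direct computation gives
\begin{equation}\label{mor}
k\cdot\nabla_\xi b=D-\frac1{\jb\zeta\jb\xi}-b\,\frac{k\cdot\xi}{\jb\zeta^2},\qquad\frac{\jb k}{\jb\xi^4}\le D\le\jb k,\qquad\frac{b^2}D=\frac{\jb\xi}{\jb\zeta}Y .
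\end{equation}
In particular $1/D\le\Lambda$, and $|\rho_g|_w\lesssim\|g\|_{wD}$ by \eqref{trace}.

The function $Y$ is small along outgoing free trajectories:
\begin{equation}\label{out}
\jb\xi^2Y(k,\xi)\lesssim\jb{\xi+uk}^4,\qquad0\le u\le1 .
\end{equation}
Indeed, with $\xi_0=\xi+uk$, the triangle inequality in $\R^{1+d}$ gives $|\jb\xi-u\jb k|\le\jb{\xi_0}$. Therefore
\[
2(1+c)=\Big|\frac k{\jb k}+\frac\xi{\jb\xi}\Big|^2+\frac1{\jb k^2}+\frac1{\jb\xi^2}\lesssim\frac{\jb{\xi_0}^2}{\jb\xi^2},
\]
and \eqref{out} follows from $Y\le\jb\xi^2(1+c)^2$.

Let $\phi(t)$ be real with $[\phi(t)]\lesssim1$, and set $\mathcal T=-v\cdot\nabla_x+\Theta[\phi]$. For fixed $\eps$ and $\ell$, the linear kinetic equations below are bounded perturbations of free transport in each standard norm. They thus have unique mild solutions, and energy identities are justified by density.

\begin{lem}\label{av}
Let $w$ be standard, and let $\pa_tg=\mathcal Tg+e$ on $I=[t_0,t_0+\tau]$, with $\tau\le1$. Then
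\begin{equation}\label{E1}
\sup_I\|g\|_w^2+\int_I\|g\|^2_{wD}\lesssim\|g(t_0)\|_w^2+\int_I\|e\|^2_{w\Lambda}.
\end{equation}
If $g(t_0)=0$ and $g^\circ$ solves the same problem with $\phi=0$, then
\begin{equation}\label{E2}
\sup_I\|\Theta[\phi]g^\circ\|^2_{wY}+\frac1\tau\int_I\|g-g^\circ\|^2_{wD}\lesssim\int_I\|e\|^2_{w\Lambda}.
\end{equation}
\end{lem}

\begin{proof}
In Fourier variables, $-v\cdot\nabla_x$ becomes $k\cdot\nabla_\xi$. Hence
\begin{equation}\label{id}
\frac d{dt}\|g\|_\varpi^2=\int(\pa_t\varpi-k\cdot\nabla_\xi\varpi)\,\mathbf g^2d\zeta+2\re(g,\Theta[\phi]g+e)_\varpi .
\end{equation}
Take $\varpi=w(1+b)$. Then \eqref{mor}, Lemma \ref{bil} i), Cauchy--Schwarz and Gronwall's lemma give \eqref{E1}.

Next, $\wh g^\circ(t,k,\xi)=\int_0^{t-t_0}\wh e(t-u,k,\xi+uk)\,du$. By \eqref{sig} and \eqref{out}, with $k'=k-p$,
\[
\sqrt{wY}\,\big|\pa_\xi^\alpha\wh{\Theta[\phi]g^\circ}\big|(k,\xi)\lesssim\int\jb p^M|\wh\phi(p)|\int_0^{t-t_0}\big(\sqrt w\jb\xi^2\mathbf e\big)(t-u,k',\xi+uk')\,du\,dp .
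\]
Since $\int_0^1\jb{\xi+uk'}^{-2}du\lesssim\jb{k'}^{-1}$, the square of the inner integral is at most a constant times $\int(w\Lambda\mathbf e^2)(t-u,k',\xi+uk')\,du$. Integration in $\zeta$ bounds the first term of \eqref{E2}.

Finally, $h=g-g^\circ$ solves $\pa_th=\mathcal Th+\Theta[\phi]g^\circ$. Identity \eqref{id} with $\varpi=wb$, together with $b^2/D\le Y$, gives
\[
\int_I\|h\|^2_{wD}\lesssim\int_I\big(\|h\|_w^2+\|\Theta[\phi]g^\circ\|^2_{wY}\big).
\]
Both terms in the integrand on the right have been bounded uniformly in time.
\end{proof}

\section{The linearized Wigner equation}\label{sec4}

\subsection{Penrose stability}

A \emph{background} is a real, $(\eps/\ell,c_0/2)$-stable function $F$ such that $F$ and $\pa_tF$ are bounded in $E^{m_1}$ on $[0,T]$. The integer $m_1$ is taken large enough for the finitely many weights that we use. Set
\[
\phi=V_\ell*\rho_F,\qquad\mathcal Lg=\mathcal Tg+\mathcal B(g,F),
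\]
and let $S(t,t_0)$ be the propagator of $\mathcal L$. Given $\varrho(t,x)$, let $g_\varrho$ solve
\begin{equation}\label{grho}
\pa_tg_\varrho=\mathcal Tg_\varrho+\Theta[V_\ell*\varrho]F,\qquad g_\varrho(t_0)=0,
\end{equation}
and let $\mathcal K\varrho$ be the density of $g_\varrho$.

\begin{prop}\label{lin}
Let $w$ be standard. There is $\tau>0$ such that, on any interval $I\subset[0,T]$ starting at $t_0$ and of length at most $\tau$,
\begin{equation}\label{inv}
\int_I|\varrho|_w^2\lesssim\int_I|\varrho-\mathcal K\varrho|_w^2 .
\end{equation}
Moreover, for all $t_0\in[0,T]$,
\begin{equation}\label{S}
\sup_{[t_0,T]}\|S(t,t_0)g\|_w^2+\int_{t_0}^T\|S(t,t_0)g\|^2_{wD}\,dt\lesssim\|g\|_w^2 .
\end{equation}
\end{prop}

\begin{proof}
$\bullet$ {\bf Step 1. Freezing the coefficients.} Define $\mathcal K^\circ$ like $\mathcal K$, with $\phi=0$ and with $F(t_0)$ in the source. By Lemmas \ref{bil} iv) and \ref{av}, the operator $\mathcal K-\mathcal K^\circ$ has norm $O(\tau^{1/2})$ on $L^2(I;|\cdot|_w)$. It suffices to prove \eqref{inv} for $\mathcal K^\circ$, uniformly in $\tau\le1$.

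For a function $A(p',p)$, let $\Op(A)$ map $\wh\varrho$ to $(2\pi)^{-d}\int A(k-p,p)\wh\varrho(p)\,dp$. By Cauchy--Schwarz, its norm for $|\cdot|_w$ satisfies
\begin{equation}\label{schur}
\|\Op(A)\|\lesssim\sup_p\|\jb{p'}^MA(p',p)\|_{L^2_{p'}} .
\end{equation}
If $A$ is the Fourier transform in $x$ of $a(x,p)$, then $\Op(A)=a(x,D_x)$. Write the kernel of a product of two such operators and use the mean value theorem in $p$. Then \eqref{schur} gives
\begin{equation}\label{comp}
\|a(x,D_x)a'(x,D_x)-(aa')(x,D_x)\|\lesssim\sup_p\|\nabla_pa\|_{H^M_x}\,\sup_p\|a'\|_{H_x^{M+d+1}} .
\end{equation}

The operator $\mathcal K^\circ$ is a causal convolution in time. Its Laplace transform $K(z)$ has kernel $A_z(p',p,p+p')$, where
\[
A_z(p',p,k)=-\wh V(\ell p)\int_0^\infty e^{-zu}\sigma_\eps(u\,p\cdot k)\wh F(t_0,p',uk)\,du .
\]
Let $F^*(p')=\sup_\xi\jb\xi^3(|\wh F|+|\nabla_\xi\wh F|)(t_0,p',\xi)$. By Sobolev embedding, $\jb{p'}^{M+2}F^*$ is bounded in $L^2$. If $|k-p|\le|p'|$ and $\re z\ge1$, then
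\[
|\nabla_kA_z|\lesssim F^*(p')\int_0^\infty e^{-u\re z}\,\frac{u|p|+u^2|p||k|}{\jb{uk}^3}\,du\lesssim\frac{\jb{p'}F^*(p')}{\re z}.
\]
By \eqref{schur}, we may thus replace $A_z(p',p,p+p')$ by $A_z(p',p,p)$. After rescaling $u$ by $\ell$, this reads
\[
K(z)=a_z(x,D_x)+O(1/\re z),\qquad a_z(x,p)=\mathcal P_{\eps/\ell}(\ell z,\ell p,F(t_0,x,\cdot)).
\]

$\bullet$ {\bf Step 2. Inversion.} In $H_x^{M+d+1}$, the symbol $a_z$ is bounded by $C\int_0^\infty u|p|^2\jb{up}^{-3}du\lesssim1$. The gradient in $p$ of its integrand is $O(e^{-u\re z})$, since $|\ell p||\nabla\wh V(\ell p)|\lesssim1$. Hence $\nabla_pa_z=O(1/\re z)$.

By stability, $a_z'=a_z/(1-a_z)$ obeys the same bounds. By \eqref{comp}, $1+a'_z(x,D_x)$ is a left and right inverse of $1-K(z)$ up to $O(1/\re z)$. So $(1-K(z))^{-1}$ is holomorphic and uniformly bounded for $\re z\ge z_0$, with $z_0$ independent of $\eps$ and $\ell$. By the Paley--Wiener theorem, $1-\mathcal K^\circ$ has a causal inverse, bounded on $e^{z_0t}L^2(t_0,\infty;|\cdot|_w)$. This proves \eqref{inv}.

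$\bullet$ {\bf Step 3. Conclusion.} If $\pa_tg=\mathcal Lg$, then $g=g'+g_{\rho_g}$, where $\pa_tg'=\mathcal Tg'$ and $g'(t_0)=g(t_0)$. Thus $(1-\mathcal K)\rho_g=\rho_{g'}$. The quantity $\int_I|\rho_g|_w^2$ is finite for fixed $\ell$, by \eqref{E1} and Lemma \ref{bil} iv). By \eqref{inv} and \eqref{E1}, it is at most $C\|g(t_0)\|_w^2$. One more use of \eqref{E1} gives \eqref{S} on $I$. We iterate over intervals of length $\tau$.
\end{proof}

\subsection{An approximate solution}

\begin{lem}\label{app}
Let $m_1$ and $J$ be given. If $m$ is large enough and $\ell$ small enough, there is a background $F$ with $F(0)=F^0$ and
\[
\sup_{[0,T]}\|F-f\|_{E^{m_1}}\lesssim\ell,\qquad\sup_{[0,T]}\|\mathcal W(F)\|_{E^{m_1}}\lesssim\ell^J .
\]
\end{lem}

\begin{proof}
We work in the spaces $\mathrm H^\lambda_{m_1+1}$. Taylor's formula for $\wh V(\ell p)\sigma_\eps(p\cdot\xi)-c_V\,p\cdot\xi$ gives $\mathcal W(f)=O(\ell)$. With $\mathcal L$ the linearization at $f$, define $h_0=0$ and
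\[
\pa_th_{j+1}=\mathcal Lh_{j+1}-\mathcal W(f)+\mathcal B(h_j,h_j),\qquad h_{j+1}(0)=F^0-f(0).
\]
The map $\mathcal B$ is uniformly bounded with a finite loss of derivatives, by Lemma \ref{bil} iv). So \eqref{S} and Duhamel's formula give $h_j=O(\ell)$ and $h_{j+1}-h_j=O(\ell^{j+1})$, with a finite loss at each step. Since
\[
\mathcal W(f+h_J)=\mathcal B(h_{J-1},h_{J-1})-\mathcal B(h_J,h_J),
\]
we can take $F=f+h_J$. The equation bounds $\pa_tF$, and stability is an open condition.
\end{proof}

From now on $F$ is this background, $r=d+1$ and $s=3d+4$.

\subsection{An energy with dissipation}

Define the Hermitian form
\[
\mathcal E_t(g)=\|g\|^2_{w_s}+A_0\int_t^T\|S(t',t)g\|^2_{w_{s+1}D}\,dt' .
\]

\begin{lem}\label{sym}
If $A_0$ is large enough, then $\mathcal E_t(g)\simeq\|g\|^2_{w_s}$. For real $\phi'$,
\begin{equation}\label{nl}
|\re\mathcal E_t(g,\Theta[\phi']g)|\lesssim\{\phi'\}\,\mathcal E_t(g).
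\end{equation}
If $\pa_tg=\mathcal Lg+e$, then
\begin{equation}\label{diss}
\frac d{dt}\mathcal E_t(g)+|\rho_g|^2_{w_{s+1}}\le C\mathcal E_t(g)+2\re\mathcal E_t(g,e).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{S}, the integral in $\mathcal E_t(g)$ is at most $C\|g\|^2_{w_{s+1}}$. This gives the equivalence, and \eqref{nl} then follows from the two bounds of Lemma \ref{bil} iii).

We have $\pa_t(S(t',t)g(t))=S(t',t)e(t)$. So the derivative of the integral is $-\|g\|^2_{w_{s+1}D}$, plus the term containing $e$. In the derivative of $\|g\|_{w_s}^2$, the operator $\mathcal T$ contributes $O(\|g\|^2_{w_s})$. Finally, $w_s^2=w_{s+1}w_{s-1}$ and Lemma \ref{bil} iv) give
\[
|(g,\mathcal B(g,F))_{w_s}|\le\|g\|_{w_{s+1}D}\|\mathcal B(g,F)\|_{w_{s-1}\Lambda}\lesssim\|g\|_{w_{s+1}D}|\rho_g|_{w_{s+1}}\lesssim\|g\|^2_{w_{s+1}D}.
\]
This term is absorbed for $A_0$ large.
\end{proof}

\section{The damped many-body dynamics}\label{sec5}

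\subsection{The absorbing potential}

Set $\theta=N^{-1}\ell^{-d-2}$ and $\nu=N^{-1}\ell^{-(d+1)/2}$, and assume $\theta\le1$. For a configuration $X=(x_j)_j$, let
\[
\rho_X=\frac1N\sum_j\delta_{x_j}-\rho_F(t),\qquad\phi_X=V_\ell*\rho_X .
\]
With $M$ as in the definition of $\{\cdot\}$, introduce the Hilbert seminorm
\[
|\varrho|_*^2=\int\jb k\jb{\ell k}^{2M+d+2}|\wh V(\ell k)\wh\varrho(k)|^2dk\lesssim|\varrho|^2_{w_{s+1}} .
\]
The absorbing potential is
\begin{equation}\label{n}
n(t,X)=A\,\ell^{-(d+3)/2}\big(\nu^2+|\rho_X|_*^2\big)^{1/2},
\end{equation}
where $A$ is a large constant. By Cauchy--Schwarz,
\begin{equation}\label{dom}
\{\phi_X\}\le C\ell^{-(d+3)/2}|\rho_X|_*\le CA^{-1}n(t,X),
\end{equation}
with $C$ independent of $A$.

For every $\alpha$, we have $|N^{-1}(\ell\pa_{x_j})^\alpha\delta_{x_j}|_*\lesssim\nu$. The derivatives of order $i\ge1$ of $y\mapsto(\nu^2+|y|_*^2)^{1/2}$ are $O(\nu^{1-i})$. Consequently, if $X$ and $X'$ differ by the position of one particle and $|\alpha|\ge1$,
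\begin{equation}\label{lip}
|n(X)-n(X')|+|(\ell\pa_{x_j})^\alpha n(X)|\le C_\alpha A\theta .
\end{equation}
For fixed parameters, $n$ is bounded with all its derivatives in $X$. The equation
\begin{equation}\label{damp}
\pa_t\Phi=\mathcal A\Phi,\qquad\mathcal A=-\tfrac i\eps H-n(t,X),
\end{equation}
thus has a contractive propagator $\mathcal U(t,t_0)$ that preserves Sobolev regularity. With $U(t)=e^{-itH/\eps}$,
\begin{equation}\label{duh}
U(t-t_0)-\mathcal U(t,t_0)=\int_{t_0}^tU(t-t')\,n(t')\,\mathcal U(t',t_0)\,dt' .
\end{equation}

\subsection{The energy estimate}

An $\mathfrak H$-valued distribution $G$ on $\R^{2d}$ can be seen as a family $G(X)$ of $\mathfrak K$-valued distributions. Then $\mathcal E_t(G)=\int\mathcal E_t(G(X))\,dX$.

\begin{lem}\label{en}
If $A$ is large enough, any solution of
\begin{equation}\label{eqG}
\pa_tG=(\mathcal A+\mathcal L+\Theta[\phi_X])G+e
\end{equation}
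satisfies
\[
\sup_{[t_0,T]}\|G\|^2_{w_s}+\int_{t_0}^T|\rho_G|^2_{w_{s+1}}\lesssim\|G(t_0)\|^2_{w_s}+\int_{t_0}^T\|e\|^2_{w_s}.
\]
\end{lem}

\begin{proof}
The group $U$ acts on $X$ only. It commutes with $\mathcal L$ and preserves $\mathcal E_t$. Apply \eqref{diss} to $U(-t)G$, and \eqref{nl} for each $X$:
\[
\frac d{dt}\mathcal E_t(G)+|\rho_G|^2_{w_{s+1}}\le C\mathcal E_t(G)+\|e\|^2_{w_s}+\int\big(C\{\phi_X\}-2n\big)\mathcal E_t(G(X))\,dX .
\]
By \eqref{dom}, the last integral is nonpositive for $A$ large.
\end{proof}

Let $\fg(t)=\mu_N-F(t)$, so that $\mathcal D(\Phi,F(t))=\|\fg(t)\Phi\|_{w_s}$.

\begin{prop}\label{key}
For $A$ large enough, every solution $\Phi(t)=\mathcal U(t,t_0)\Phi^0$ satisfies $\mathcal M(\Phi(t))\lesssim\mathcal M(\Phi^0)$. Moreover $G=\fg\Phi$ solves \eqref{eqG} with
\begin{equation}\label{err}
\|e\|_{w_s}+\|[n,\mu_N]\Phi\|_{w_s}\lesssim(\theta\ell^{-d}+\ell^J)\mathcal M(\Phi^0),
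\end{equation}
and
\begin{equation}\label{keyest}
\sup_{[t_0,T]}\|\fg\Phi\|_{w_s}+\ell^{\frac{d+3}2}\|n\Phi\|_{L^2(t_0,T;\mathfrak H)}\lesssim\|\fg(t_0)\Phi^0\|_{w_s}+(\theta\ell^{-d}+\ell^J)\mathcal M(\Phi^0).
\end{equation}
\end{prop}

\begin{proof}
By \eqref{weyl},
\begin{equation}\label{Wb}
\|\pa_\xi^\alpha W_j(\zeta)\Phi\|\lesssim\jb{\ell k}^r\sum_{|\alpha'|\le r}\|P_j^{\alpha'}\Phi\|,\qquad|\alpha|\le r .
\end{equation}
Thus $\|\fg\Phi\|_{w_s}\lesssim\ell^{-d}\mathcal M(\Phi)$, and by density we may assume $\Phi^0\in H^\infty$. Since $s\ge d+r+3$, all the terms below then have finite norm.

$\bullet$ {\bf Step 1. Moments.} Let $\mathcal V(X)$ be the potential energy in $H$. For $1\le|\alpha|\le r$,
\[
\pa^\alpha_{x_j}\mathcal V=\pa^\alpha(\phi+\phi_X)(x_j)-N^{-1}\pa^\alpha V_\ell(0),
\qquad\text{so}\qquad\eps^{|\alpha|-1}|\pa_{x_j}^\alpha\mathcal V|\lesssim1+\{\phi_X\}.
\]
Commute $P_j^\alpha$ with \eqref{damp} and use \eqref{lip}. With $C$ independent of $A$, we get
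\[
\frac d{dt}\sum_{|\alpha|\le r}\|P_j^\alpha\Phi\|^2\le\int\big(C(1+A)+C\{\phi_X\}-2n\big)\sum_{|\alpha|\le r}|P_j^\alpha\Phi|^2dX .
\]
We fix $A$ so that \eqref{dom} absorbs the term $C\{\phi_X\}$, here and in Lemma \ref{en}. The bound on $\mathcal M$ follows.

$\bullet$ {\bf Step 2. The equation for $G$.} Let $X^{j,\xi}$ be $X$ with $x_j$ replaced by $x_j-\eps\xi$. For any function $h(X)$, \eqref{weyl} gives $[h,W_j(\zeta)]=(h(X)-h(X^{j,\xi}))W_j(\zeta)$. It also gives
\[
\tfrac i\eps\big[\tfrac12|P|^2,W\big]=k\cdot\nabla_\xi W,\qquad\tfrac i\eps\big(e^{ip\cdot x}-e^{ip\cdot(x-\eps\xi)}\big)W(k,\xi)=-\sigma_\eps(p\cdot\xi)W(k-p,\xi).
\]
Moreover,
\[
\mathcal V(X)-\mathcal V(X^{j,\xi})=(\phi+\phi_X)(x_j)-(\phi+\phi_X)(x_j-\eps\xi)+N^{-1}\big(V_\ell(\eps\xi)-V_\ell(0)\big).
\]
Combining these, with functions of $X$ placed on the left, we obtain the exact identity
\begin{equation}\label{klim}
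\tfrac i\eps[H,\wh\mu_N]=k\cdot\nabla_\xi\wh\mu_N+\mathcal F\big(\Theta[\phi+\phi_X]\mu_N\big)+\frac i{N\eps}\big(V_\ell(\eps\xi)-V_\ell(0)\big)\wh\mu_N .
\end{equation}
Since $\rho_G(X)=\rho_X\Phi(X)$, we have $\Phi\,\Theta[\phi_X]F=\mathcal B(G,F)$. Subtracting the equation for $F$ therefore yields \eqref{eqG}, with
\begin{gather*}
\wh e=\frac1N\sum_jh_j(X,\xi)W_j(\zeta)\Phi-\wh{\mathcal W(F)}\,\Phi,\\
h_j=n(X)-n(X^{j,\xi})+\frac i{N\eps}\big(V_\ell(\eps\xi)-V_\ell(0)\big).
\end{gather*}
By \eqref{lip} and $\eps\le\ell$, both parts of $h_j$ are $O(\theta\jb{\ell\xi})$, and so are their derivatives in $\xi$. Now \eqref{Wb} and $\int\jb{\ell\zeta}^{2r+2-2s}d\zeta\lesssim\ell^{-2d}$ give \eqref{err}.

$\bullet$ {\bf Step 3. Conclusion.} By \eqref{n},
\[
\ell^{d+3}\|n\Phi\|^2\lesssim\nu^2\|\Phi\|^2+\int|\rho_X|_*^2|\Phi(X)|^2dX\lesssim\nu^2\|\Phi\|^2+|\rho_G|^2_{w_{s+1}} .
\]
As $\nu\le\theta\ell^{-d}$, Lemma \ref{en} gives \eqref{keyest}.
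\end{proof}

\begin{Rem}\label{fock}
The number of particles was used only through $\frac1N\sum_j1\lesssim1$. The results of this section, and hence Theorem \ref{thm1}, hold for any number $\mathcal N\le2N$ of particles with the same factor $1/N$. They therefore hold on the direct sum of these sectors.
\end{Rem}

\section{End of the proof of the Vlasov--Benney limit}\label{sec6}

\subsection{Proof of Theorem \ref{thm1}}
Since $s>d$, we have $\|\mu_N(a)\|\lesssim\|\wh a\|_{L^1}\lesssim\|a\|_{H^s}$. So \eqref{main} is trivial unless $\ell$ is small and $\theta\le1$. Take $J=d+3$ in Lemma \ref{app}, and set $\Phi(t)=\mathcal U(t,0)\Psi^0$. By Cauchy--Schwarz in $\zeta$,
\[
\Big\|\Big(\mu_N(a)-\int af\Big)\Psi\Big\|\lesssim\|a\|_{H^s}\big(\|\Psi-\Phi\|+\|\fg\Phi\|_{w_s}+\|F-f\|_{L^2}\big).
\]
By \eqref{duh} and \eqref{keyest}, the first two terms are at most
\[
C\ell^{-(d+3)/2}\big(\mathcal D(\Psi^0,F^0)+N^{-1}\ell^{-2d-2}+\ell^{d+3}\big).
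\]
The third is $O(\ell)$. \qed

\subsection{Proof of Corollary \ref{cor}}
Take for $F^0$ the Wigner function of $\gamma^0$, which is $e^{\eps\Delta/4}f^0=f^0+O(\eps)$. For the first three states, we check that
\begin{equation}\label{var}
\Big\|\Big(\frac1N\sum_jB_j-\Tr\gamma^0B\Big)\Psi^0\Big\|^2\le\frac2N\Tr(\gamma^0B^*B),\qquad B=\pa_\xi^\alpha W(\zeta).
\end{equation}
For the product state this follows from independence. For the quasi-free state, set $\widetilde B=\sum_jB_j-\Tr\omega B$. Then \eqref{var} follows from Wick's rule:
\begin{equation}\label{wick}
\langle\widetilde B\Psi^0,\widetilde{B'}\Psi^0\rangle=\Tr\big(B^*(1-\omega)B'\omega\big).
\end{equation}

For exactly $N$ fermions we use Lieb's construction \cite{Lieb}. Write $\omega=\sum\lambda_i|e_i\rangle\langle e_i|$. As $0\le\lambda_i\le1$ and $\sum\lambda_i=N$, there is an orthogonal projection $\Pi$ of rank $N$ with diagonal $(\lambda_i)$ in this basis. Conjugate it by independent uniform phases $e_i\mapsto e^{i\alpha_i}e_i$. This gives a random projection $\Pi'$ of mean $\omega$, and we take the mixture of the associated Slater determinants. In each determinant, the variance of $\sum_jB_j$ is at most $\Tr(\Pi'B^*B)$. Moreover, since $|\Pi_{ij}|^2\le\lambda_i\lambda_j$,
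\[
\mathbb E|\Tr B(\Pi'-\omega)|^2=\sum_{i\ne j}|B_{ji}|^2|\Pi_{ij}|^2\le\Tr(\omega B^*B).
\]
This proves \eqref{var}.

For all three states, $\mathcal M(\Psi^0)\lesssim1$. By \eqref{var} and \eqref{weyl}, $\mathcal D(\Psi^0,F^0)^2\lesssim N^{-1}\ell^{-2d}$. By Markov's inequality, a random determinant as above satisfies these two bounds, with larger constants, with probability at least $1/2$. We conclude by \eqref{main}, since $(5d+7)/2\le3d+3$. For the quasi-free state we use Remark \ref{fock}: the sectors $\mathcal N>2N$ contribute $O(N^{-1/2})$, by \eqref{var} with $B=1$. \qed

\subsection{Proof of Proposition \ref{neg}}
Let $f^0(x,v)=\lambda^d\pi^{-d}e^{-|\lambda x|^2-|v-\lambda x|^2}$. For $\lambda$ small, \eqref{pauli} holds, and $|\mathcal P_1|\le1/4$ for every $V\ge0$ of integral one. Let $f$ solve \eqref{VB} with $c_V=1$. At $t=0$,
\[
\frac d{dt}\|\rho_f\|_{L^2}^2=2\int v\cdot\nabla\rho_f\,f\,dxdv<0 .
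\]
Fix $T$ so small that $\|\rho_f(T)\|_{L^2}<\|\rho_f(0)\|_{L^2}$ and that $f$ is $(1,1/2)$-stable for all these $V$. By Wick's rule,
\[
\frac1N\langle\Psi^0,H\Psi^0\rangle\to\int\frac{|v|^2}2f^0+\frac12\|\rho_f(0)\|^2_{L^2}-\frac12I_V,\qquad I_V=\iint V(y)|\mathcal F_vf^0(x,y)|^2dxdy .
\]
Since $V\ge0$, the left-hand side bounds the kinetic energy per particle at time $T$. If $f_N(T)\to f(T)$, the Husimi functions are nonnegative and have the same limit. So the right-hand side bounds $\int\frac{|v|^2}2f(T)$. But \eqref{VB} conserves $\int\frac{|v|^2}2f+\frac12\|\rho_f\|^2_{L^2}$, and we obtain $I_V\le\|\rho_f(T)\|^2_{L^2}$. This is false for a sufficiently narrow Gaussian $V$, for which $I_V$ is close to $\|\rho_f(0)\|^2_{L^2}$. \qed

\section{The collision term}\label{sec7}

We now prove Theorem \ref{thm2}. Assumption {\bf A1} holds for large $N$ with a smaller $c_0$. We take $F^0$ as in the proof of Corollary \ref{cor}, and $J$ such that $\ell^J\le1/N$. We write $O_\ell(y)$ for a quantity bounded by $C\ell^{-C_d}y$, where $C_d$ depends only on $d$. The constant $C$ may depend on the fixed Fourier variables at which we evaluate.

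\subsection{Reduction to the linearized equation}

Set $\|G\|^2_{(\xi)}=\int\jb{\ell k}^{-2s}\|\wh G(k,\xi)\|^2dk$. By \eqref{trace}, $\|G\|_{(\xi)}\le C_\xi\|G\|_{w_s}$.

\begin{lem}\label{rpa}
Let $G^0=\fg(0)\Psi^0$. For each $\xi$, uniformly on $[0,T]$,
\[
\|\fg(t)\Psi(t)-U(t)S(t,0)G^0\|_{(\xi)}=O_\ell(N^{-1}).
\]
\end{lem}

\begin{proof}
$\bullet$ {\bf Step 1. The data.} We regard $G^0$ itself as a wave function, by tensoring $\mathfrak K$ with the space normed by $\|\cdot\|_{w_{s-1}}$. We claim that
\begin{equation}\label{four}
\|G^0\|=O_\ell(N^{-1/2}),\qquad\|\fg(0)G^0\|_{w_s}=O_\ell(N^{-1}),\qquad\mathcal M(G^0)=O_\ell(1).
\end{equation}
By Wick's rule, the expectation of a product of at most four centered operators $\widetilde B$ is a finite sum of products of at most two traces. Each trace contains some of the $B$ and at least one factor $\omega$. The coherent state formula for $\gamma^0$ and \eqref{pauli} show that $\jb P^{4r}\omega$ has operator norm $O(1)$ and trace norm $O(N)$. Take the $B$ among $\pa^\alpha_\xi W(\zeta)$, $\pa_\xi^{\alpha}W(\zeta')$, their adjoints and $P^{\alpha}$, with total order at most $4r$. By \eqref{weyl}, the expectation is $O(N^2\jb{\ell k}^{4r}\jb{\ell k'}^{4r})$, and $N^2$ improves to $N$ if there are at most three factors. Since $2(s-1)-4r>2d$, integration gives \eqref{four}.

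The same bounds with $B=1$ give $\|(\frac{\mathcal N}N-1)^2\Psi^0\|+\|(\frac{\mathcal N}N-1)G^0\|=O_\ell(N^{-1})$. The sectors $\mathcal N>2N$ thus contribute $O_\ell(N^{-1})$ to each term of the lemma, and we discard them. On the remaining sectors, $n=O_\ell(1)$ and $\|\fg\Phi\|_{(\xi)}=O_\ell(\|\Phi\|)$.

$\bullet$ {\bf Step 2. The damped dynamics.} Let $\Phi=\mathcal U(t,0)\Psi^0$, $G=\fg\Phi$ and $G_1=S(t,0)\mathcal U(t,0)G^0$. Apply \eqref{keyest} to the datum $G^0$. By \eqref{four}, $\|n\,\mathcal UG^0\|_{L^2_t}=O_\ell(N^{-1})$. Since $S$ commutes with $n$, \eqref{S} and \eqref{duh} give
\[
\|nG_1\|_{L^2_t(w_{s-1})}+\sup_t\|G_1-USG^0\|_{w_s}=O_\ell(N^{-1}).
\]
The difference $G-G_1$ solves \eqref{eqG} with zero datum and source $e+\Theta[\phi_X]G_1$. By \eqref{err}, Lemma \ref{bil} iii) and \eqref{dom}, this source is $O_\ell(N^{-1})$ in $L^2_t(w_s)$. Lemma \ref{en} gives $\|G-G_1\|_{w_s}=O_\ell(N^{-1})$. It follows that $\|nG\|_{L^2_t(w_s)}=O_\ell(N^{-1})$.

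$\bullet$ {\bf Step 3. Removing the damping.} Fix $t'$ and set $\Phi'=n(t')\Phi(t')$. By \eqref{lip} and \eqref{err},
\[
\mathcal M(\Phi')=O_\ell(1),\qquad\|\fg(t')\Phi'\|_{w_s}\le\|nG(t')\|_{w_s}+O_\ell(N^{-1}).
\]
Split $U(t-t')\Phi'$ according to \eqref{duh}, and apply \eqref{keyest} to the datum $\Phi'$ at time $t'$. This gives
\[
\|\fg(t)U(t-t')\Phi'\|_{(\xi)}=O_\ell\big(\|nG(t')\|_{w_s}+N^{-1}\big).
\]
Integrating in $t'$ and using \eqref{duh} again, we find $\|\fg(\Psi-\Phi)\|_{(\xi)}=O_\ell(N^{-1})$.
\end{proof}

For a Hilbert-valued $G$, define the distribution $\mathcal C[G]$ by
\[
\wh{\mathcal C[G]}(p,\xi)=(2\pi)^{-d}\int\wh V(\ell k)\,\sigma_\eps(k\cdot\xi)\,\big\langle\wh G(k,0),\wh G(k+p,\xi)\big\rangle\,dk .
\]
Take the expectation of \eqref{klim}. In the variables $(x,v)$ its last term is purely imaginary, while $f_N$ is real. Hence
\[
\mathcal W(f_N)=\re\mathcal C\big[(\mu_N-f_N)\Psi\big].
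\]
Now $(\mu_N-f_N)\Psi$ is the projection of $\fg\Psi$ onto $\Psi^\perp$, and $USG^0$ already takes its values in $\Psi^\perp$. By Lemma \ref{rpa}, $(\mu_N-f_N)\Psi-USG^0=O_\ell(N^{-1})$.

Let $\mathsf u(t)$ be the propagator of $\frac12|P|^2+\phi(t,x)$. With values in the Hilbert--Schmidt class $\mathfrak S_2$, define
\[
\wh Z^0(t,\zeta)=\ell^{d/2}\big(1-\tfrac Nq\gamma^0\big)^{1/2}\mathsf u(t)^*W(\zeta)\mathsf u(t)(\gamma^0)^{1/2},\qquad Z(t)=S(t,0)Z^0(0).
\]
Then $\pa_tZ^0=\mathcal TZ^0$ and $\|\wh Z^0\|\le\ell^{d/2}$. By \eqref{wick}, the families $\wh Z^0(0,\zeta)$ and $(N\ell^d)^{1/2}\wh G^0(\zeta)$ have the same scalar products. Therefore, at each fixed Fourier variable,
\begin{equation}\label{red}
N\ell^{d+1}\mathcal W(f_N)=\ell\re\mathcal C[Z]+O_\ell(N^{-1/2}).
\end{equation}
We choose $\beta_1(d)$ so that this error tends to zero and $\theta\le1$. It remains to find the limit of $\ell\,\mathcal C[Z]$.

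\subsection{Locality of the response}

At high frequency, a perturbation that has left the region of bounded $\xi$ does not come back before a time of order one.

\begin{lem}\label{loc}
There is $T_0\in(0,1]$ with the following property. Let $\varrho=\varrho_N$ be bounded in $L^2((0,T_0)\times\R^d)$, with spectrum in $\{\ell|k|\ge\delta_0\}$ for some $\delta_0>0$. Let $g$ solve \eqref{grho} with $t_0=0$, and let $g^\circ$ solve the same problem with $\phi=0$. Then, for each $\xi$, $(\wh g-\wh g^\circ)(\cdot,\cdot,\xi)\to0$ in $L^2((0,T_0)\times\R^d_k)$.
\end{lem}

\begin{proof}
Let $w=\jb\zeta^{-1}$, $w'=\jb\zeta^{-2}$ and $e=\Theta[V_\ell*\varrho]F$. By Lemma \ref{bil} iv), $\int\|e\|^2_{w\Lambda}\lesssim1$ and $\int\|e\|^2_{w'\Lambda}\to0$. So the quantities in \eqref{E1} and \eqref{E2} are bounded for the weight $w$, and tend to zero for $w'$.

$\bullet$ {\bf Step 1. No incoming part.} Let $\Gamma=2t\,k\cdot\xi+|\xi|^2$, so that $|\xi|^2\le2\Gamma+4t^2|k|^2$. For any constant $C$, if $4Ct^2\le1$,
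\[
(\pa_t-k\cdot\nabla_\xi)\Gamma+C|\xi||\nabla_k\Gamma|=-2t|k|^2+2Ct|\xi|^2\le4Ct\,\Gamma .
\]
We take $C$ from Lemma \ref{bil} ii), and this fixes $T_0$. The multiplier $a=\Gamma_+^2/\jb\zeta^4$ then satisfies
\[
(\pa_t-k\cdot\nabla_\xi)a+C|\xi||\nabla_ka|\lesssim a,\qquad wa^2\lesssim w'\Lambda .
\]
By \eqref{id} and Lemma \ref{bil} ii),
\[
\frac d{dt}\|g\|^2_{wa}\lesssim\|g\|^2_{wa}+\|g\|^2_{w'}+\|g\|_w\|e\|_{w'\Lambda}.
\]
Hence $\sup_t\|g\|_{wa}\to0$, and likewise for $g^\circ$. For fixed $\delta\in(0,1/4)$, we have $a\ge\delta^4$ on $\Omega_\delta=\{k\cdot\xi\ge0,\ |\xi|\ge\delta\jb\zeta\}$. So $h=g-g^\circ$ satisfies $\sup_t\|h\|_{w1_{\Omega_\delta}}\to0$.

$\bullet$ {\bf Step 2. A localized multiplier.} Let $\chi_\delta=\chi(|\xi|/(\delta\jb\zeta))$, where $\chi$ is smooth and nonincreasing, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Then
\[
-k\cdot\nabla_\xi\chi_\delta\lesssim\delta^{-1}1_{\Omega_\delta},\qquad|\xi||\nabla_k(b\chi_\delta)|\lesssim\delta,\qquad\chi_\delta\frac{b^2}D\le\Big(2\delta+\frac1{\jb\zeta}\Big)Y .
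\]
Lemma \ref{bil} ii) applies to $b\chi_\delta$, because $\jb k\simeq\jb\zeta$ on its support. Use \eqref{id} for $\pa_th=\mathcal Th+\Theta[\phi]g^\circ$ with the weight $wb\chi_\delta$. By \eqref{mor}, \eqref{E2} and Step 1,
\[
\frac d{dt}\|h\|^2_{wb\chi_\delta}+\frac12\|h\|^2_{wD\chi_\delta}\le C\|h\|^2_{wb\chi_\delta}+C\delta+o(1),
\]
with $C$ independent of $\delta$. Thus $\limsup\int_0^{T_0}\|h\|^2_{wD\chi_\delta}\lesssim\delta$. For $\xi$ in a bounded set, $1\lesssim wD\chi_\delta+C_\delta w'$. We conclude by \eqref{trace}, letting $\delta\to0$.
\end{proof}

\subsection{Profiles}

We decrease $T_0$ so that \eqref{inv} holds on $[0,T_0]$ for $w=\jb\zeta^{-1}w_s$. For fixed $t$, we claim that, locally uniformly in the other variables,
\begin{equation}\label{cov}
\ell^{-d}\big\langle\wh Z^0(t,\tfrac\eta\ell+p,\xi),\wh Z^0(t,\tfrac\eta\ell+p',\xi')\big\rangle\to\iint e^{i(p-p')\cdot x+i(\xi-\xi')\cdot v_*}f_\eta(t,x,v_*)\,dxdv_* .
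\end{equation}
Let $\gamma=\mathsf u\gamma^0\mathsf u^*$, and let $W,W'$ be the two Weyl operators in \eqref{cov}. The left-hand side equals
\[
\Tr(\gamma W^*W')-\tfrac Nq\langle W\gamma,\gamma W'\rangle_{\mathfrak S_2}.
\]
The Wigner function $h$ of $\gamma$ solves $\pa_th=\mathcal Th$, and so does $F$ up to $O(\ell^J)$. Thus $h(t)\to f(t)$ in $L^2$. Since $f(t)$ is a probability density, L\'evy's theorem applied to the Husimi functions gives $\wh h(t)\to\wh f(t)$ locally uniformly. By \eqref{weyl}, the first term therefore tends to $e^{i\kappa\eta\cdot(\xi'-\xi)/2}\wh f(t,p'-p,\xi'-\xi)$.

For the second term, $W(\zeta)\gamma$ and $\gamma W(\zeta)$ have the Wigner functions
\[
e^{-i(k\cdot x+\xi\cdot v)}h\big(x\mp\tfrac{\eps\xi}2,v\pm\tfrac{\eps k}2\big).
\]
The scalar product in $\mathfrak S_2$ is $(2\pi\eps)^d$ times that of the Wigner functions in $L^2$. This produces the quadratic part of $f_\eta$, and proves \eqref{cov}.

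Since $0\le\mathfrak pf\le1$, we have $f_\eta\ge0$. Introduce the Hilbert spaces
\[
\mathfrak X_N=L^2\big(\jb{\ell k}^{-2s}dt\,dk;\mathfrak S_2\big),\qquad\mathfrak X=L^2\big(\jb\eta^{-2s}f_\eta(t,x,v_*)\,dt\,d\eta\,dx\,dv_*\big),
\]
with $t\in(0,T_0)$. We call \emph{elementary} the finite sums $\psi$ below, and associate with them $\mathcal I_N\psi\in\mathfrak X_N$:
\[
\psi=\sum_jc_j(t,\eta)e^{-i(p_j\cdot x+\xi_j\cdot v_*)},\qquad\mathcal I_N\psi=\sum_jc_j(t,\ell k)\wh Z^0(t,k+p_j,\xi_j).
\]
Here $c_j\in C_c((0,T_0)\times(\R^d\setminus\{0\}))$. Elementary functions are dense in $\mathfrak X$, and \eqref{cov} gives $\langle\mathcal I_N\psi,\mathcal I_N\psi'\rangle\to\langle\psi,\psi'\rangle$.

We say that $h_N\in\mathfrak X_N$ has \emph{profile} $\psi\in\mathfrak X$, and write $h_N\leadsto\psi$, if
\[
\|h_N-\mathcal I_N\psi'\|\to\|\psi-\psi'\|\qquad\text{for all elementary }\psi' .
\]
The following rules are consequences of density and \eqref{cov}.
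\begin{itemize}
\item The relation is linear. Every $\psi$ is a profile, and $h_N\leadsto0$ means $\|h_N\|\to0$.
\item Scalar products converge. Before integration in time, they converge in $L^1(0,T_0)$. Expanding squares, it follows that profiles can be integrated in a parameter under an integrable bound on the norms.
\item Multiplication by a bounded continuous function of $(t,\ell k)$ multiplies the profile by the same function of $(t,\eta)$.
\item The shift $k\mapsto k+p$ multiplies the profile by $e^{-ip\cdot x}$, and $\wh Z^0(t,k,\xi)\leadsto e^{-i\xi\cdot v_*}$.
\end{itemize}
Moreover, the equation for $Z^0$ and \eqref{sig} give, for $u,\ell k,\xi$ bounded,
\[
\wh Z^0(t-\ell u,k,\xi)=\wh Z^0(t,k,\xi-u\ell k)+O(\ell^{1+d/2}).
\]
By \eqref{cov}, for elementary $\psi$ we deduce
\begin{equation}\label{shift}
\mathcal I_N\psi(t-\ell u,k)\leadsto e^{iu\eta\cdot v_*}\psi .
\end{equation}

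\begin{lem}\label{prof}
If $\wh\varrho\leadsto\psi$, then $\wh g_\varrho(t,k,\xi)\leadsto\mathcal P^\xi\psi$ for each $\xi$, where
\[
\mathcal P^\xi=-\wh V(\eta)\int_0^\infty e^{iu\eta\cdot v_*}\,\sigma_\kappa\big(\eta\cdot(\xi+u\eta)\big)\,\mathcal F_vf(t,x,\xi+u\eta)\,du .
\]
\end{lem}

\begin{proof}
The function $\mathcal P^\xi$ is bounded. The map $\wh\varrho\mapsto\wh g_\varrho(\cdot,\cdot,\xi)$ is uniformly bounded on $\mathfrak X_N$, by \eqref{E1} with $w=\jb\zeta^{-1}w_s$. So we may assume $\wh\varrho=\mathcal I_N\psi$ with $\psi$ elementary. By Lemma \ref{loc}, we may then replace $\wh g_\varrho(t,k,\xi)$ by
\[
-\int_0^{t/\ell}\!\!\int\wh V(\ell k')\,\sigma_{\eps/\ell}\big(\ell k'\cdot(\xi+u\ell k)\big)\wh F(t-\ell u,p,\xi+u\ell k)\,\wh\varrho(t-\ell u,k')\,\frac{dp\,du}{(2\pi)^d},
\]
where $k'=k-p$. On the support of the integrand, $\delta_0\le\ell|k'|\le1/\delta_0$ for some $\delta_0>0$. Thus either $\ell|k|\ge\delta_0/2$, or $u\le1/\ell\lesssim|p|$. In both cases $\jb{\xi+u\ell k}^{-2}\lesssim\jb p^2\jb u^{-2}$. By the regularity of $F$, the region $|p|+u>R$ therefore contributes $O(1/R)$ in $\mathfrak X_N$.

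In the remaining region, we replace $F(t-\ell u)$ by $f(t)$, with an error $O_R(\ell)$. For fixed $(p,u)$, \eqref{shift} gives $\wh\varrho(t-\ell u,k-p)\leadsto e^{ip\cdot x}e^{iu\eta\cdot v_*}\psi$. We integrate in $(p,u)$ and let $R\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

We have $Z=Z^0+g_{\rho_Z}$, so that $(1-\mathcal K)\rho_Z=\rho_{Z^0}$. The right-hand side has profile $1$. Note that $1-\mathcal P^0=\fe(\eta,v_*)$, which is bounded away from zero. Choose $\wh\varrho\leadsto1/\fe$. By Lemma \ref{prof}, $(1-\mathcal K)\varrho$ also has profile $1$. Estimate \eqref{inv} then gives $\wh\rho_Z-\wh\varrho\to0$ in $\mathfrak X_N$. Hence
\[
\wh Z(t,k,0)\leadsto\frac1\fe,\qquad\wh Z(t,k+p,\xi)\leadsto e^{-ip\cdot x}\Big(e^{-i\xi\cdot v_*}+\frac{\mathcal P^\xi}\fe\Big).
\]
Since $\ell\sigma_\eps(k\cdot\xi)=\sigma_{\eps/\ell}(\ell k\cdot\xi)$, the function $\ell\,\wh{\mathcal C[Z]}(\cdot,p,\xi)$ converges in $L^1(0,T_0)$ to
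\begin{equation}\label{lim}
(2\pi)^{-d}\iint e^{-ip\cdot x}\Big[\wh V(\eta)\sigma_\kappa(\eta\cdot\xi)\int\Big(\frac{e^{-i\xi\cdot v_*}}{\overline\fe}+\frac{\mathcal P^\xi}{|\fe|^2}\Big)f_\eta(v_*)\,dv_*\Big]dx\,d\eta .
\end{equation}

The operator $\dd$ has Fourier multiplier $i\sigma_\kappa(\eta\cdot\xi)$, and $\int_0^\infty e^{-iuy}du=-i/(y-i0)$. So $\mathcal P^\xi$ is the Fourier transform in $v$ of
\[
\frac{\wh V(\eta)\,\dd f(v)}{\eta\cdot(v-v_*)-i0}.
\]
For $\eta\neq0$, the bracket in \eqref{lim} is therefore the Fourier transform in $v$ of
\begin{equation}\label{last}
-i\wh V(\eta)\,\dd\Big[\frac{f_\eta(v)}{\overline{\fe(\eta,v)}}+\wh V(\eta)\,\dd f(v)\int\frac{f_\eta(v_*)}{|\fe(\eta,v_*)|^2}\,\frac{dv_*}{\eta\cdot(v-v_*)-i0}\Big].
\end{equation}
Since $\im\frac1{y-i0}=\pi\delta(y)$, the formula for $\mathcal P^0$ gives
\[
\im\frac1{\overline{\fe(\eta,v)}}=-\frac{\pi\wh V(\eta)}{|\fe(\eta,v)|^2}\int\delta(\eta\cdot(v-v_*))\,\dd f(v_*)\,dv_* .
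\]
Also, $\fe(\eta,v_*)=\fe(\eta,v)$ when $\eta\cdot(v-v_*)=0$. The real part of \eqref{last}, integrated against $(2\pi)^{-d}d\eta$, is thus exactly \eqref{Q}. Together with \eqref{red}, this proves Theorem \ref{thm2}. \qed

\begin{thebibliography}{99}
\bibitem{AL} D. Ars\'enio, N. Lerner. An energy method for averaging lemmas. \emph{Pure Appl. Anal.} 3 (2021).
\bibitem{BCEP} D. Benedetto, F. Castella, R. Esposito, M. Pulvirenti. Some considerations on the derivation of the nonlinear quantum Boltzmann equation. \emph{J. Stat. Phys.} 116 (2004).
\bibitem{BPS} N. Benedikter, M. Porta, B. Schlein. Mean-field evolution of fermionic systems. \emph{Comm. Math. Phys.} 331 (2014).
\bibitem{BP} N. Boers, P. Pickl. On mean field limits for dynamical systems. \emph{J. Stat. Phys.} 164 (2016).
\bibitem{CR} E. Caglioti, F. Rousset. Long time estimates in the mean field limit. \emph{Arch. Ration. Mech. Anal.} 190 (2008).
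\bibitem{CCN} J. A. Carrillo, L. Chen, P. Nikolaev. Mean field limit towards kinetic equation with repulsive Dirac-delta potential. arXiv:2611.10603.
\bibitem{CSWZ} X. Chen, S. Shen, J. Wu, Z. Zhang. The derivation of the compressible Euler equation from quantum many-body dynamics. \emph{Peking Math. J.} 7 (2024).
\bibitem{CLS} J. Chong, L. Lafleche, C. Saffirio. From many-body quantum dynamics to the Hartree--Fock and Vlasov equations with singular potentials. arXiv:2103.10946.
\bibitem{Due} M. Duerinckx. On the size of chaos via Glauber calculus in the classical mean-field dynamics. \emph{Comm. Math. Phys.} 382 (2021).
\bibitem{DSR} M. Duerinckx, L. Saint-Raymond. Lenard--Balescu correction to mean-field theory. \emph{Probab. Math. Phys.} 2 (2021).
\bibitem{FP} M. Feistl, P. Pickl. Microscopic derivation of Vlasov--Dirac--Benney equation with short-range pair potentials. \emph{Nonlinearity} 37 (2024). arXiv:2307.06146.
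\bibitem{FPS} L. Fresta, M. Porta, B. Schlein. Effective dynamics of extended Fermi gases in the high-density regime. \emph{Comm. Math. Phys.} 401 (2023).
\bibitem{GMP} F. Golse, C. Mouhot, T. Paul. On the mean field and classical limits of quantum mechanics. \emph{Comm. Math. Phys.} 343 (2016).
\bibitem{GP} F. Golse, T. Paul. Empirical measures and quantum mechanics: applications to the mean-field limit. \emph{Comm. Math. Phys.} 369 (2019).
\bibitem{HKN} D. Han-Kwan, T. T. Nguyen. Instabilities in the mean field limit. \emph{J. Stat. Phys.} 162 (2016).
\bibitem{HKR16} D. Han-Kwan, F. Rousset. Quasineutral limit for Vlasov--Poisson with Penrose stable data. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).
\bibitem{HKR25} D. Han-Kwan, F. Rousset. Semiclassical limit of cubic nonlinear Schr\"odinger equations for mixed states. arXiv preprint, October 2025.
\bibitem{JLT} P.-E. Jabin, H.-Y. Lin, E. Tadmor. Commutator method for averaging lemmas. \emph{Anal. PDE} 15 (2022).
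\bibitem{LMT} M. Lewin, P. S. Madsen, A. Triay. Semi-classical limit of large fermionic systems at positive temperature. \emph{J. Math. Phys.} 60 (2019).
\bibitem{Lieb} E. H. Lieb. Variational principle for many-fermion systems. \emph{Phys. Rev. Lett.} 46 (1981).
\bibitem{NS} H. Narnhofer, G. L. Sewell. Vlasov hydrodynamics of a quantum mechanical model. \emph{Comm. Math. Phys.} 79 (1981).
\bibitem{Ros} N. Rostoker. Superposition of dressed test particles. \emph{Phys. Fluids} 7 (1964).
\bibitem{Spohn} H. Spohn. On the Vlasov hierarchy. \emph{Math. Methods Appl. Sci.} 3 (1981).
\end{thebibliography}

\end{document}
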